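\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\ex}{\mathbb{E}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bx}{\mathbf{x}}

\title{Counting tight Hamilton cycles at the exact Dirac threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Cuckler and Kahn showed that an $n$-vertex graph of minimum degree $\delta\geq n/2$ has at least $(\delta/n-o(1))^n n!$ Hamilton cycles. We prove the corresponding theorem for hypergraphs, down to the exact threshold: for fixed $k$, every $k$-uniform hypergraph on $n$ vertices with minimum codegree $\delta\geq\lfloor (n-k+3)/2\rfloor$ has at least $(\delta/n-o(1))^n n!$ tight Hamilton cycles. The codegree condition cannot be lowered by one, and the count is optimal up to the $o(1)$ term. This answers a question of Glock, Gould, Joos, K\"uhn and Osthus. The argument includes a proof of the Katona--Kierstead conjecture for large $n$, a result recently announced by Letzter, Lang, Ranganathan and Sanhueza-Matamala.
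\end{abstract}

\maketitle

\section{Introduction}

\subsection{Counting Hamilton cycles in graphs}
By Dirac's theorem~\cite{D}, minimum degree $n/2$ forces a Hamilton cycle in a graph on $n\geq3$ vertices, and no smaller degree does. At this point the guaranteed number of Hamilton cycles jumps from zero to roughly the number in a random graph of the same density. S\'ark\"ozy, Selkow and Szemer\'edi~\cite{SSS} obtained the lower bound $c^n n!$ for a constant $c>0$. Cuckler and Kahn~\cite{CK} then proved that every graph of minimum degree $\delta\geq n/2$ has at least $(\delta/n-o(1))^n n!$ Hamilton cycles. Neither result needs any slack in the degree condition.

\subsection{Tight Hamilton cycles in hypergraphs}
Let $G$ be a $k$-uniform hypergraph, or \emph{$k$-graph}, on $n$ vertices. Its \emph{minimum codegree} $\delta(G)$ is the least number of edges containing a set of $k-1$ vertices. A \emph{tight Hamilton cycle} arranges all the vertices in a circle so that any $k$ consecutive ones form an edge. We write $\Psi(G)$ for the number of such cycles.

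Katona and Kierstead~\cite{KK} conjectured in 1999 that $\Psi(G)>0$ whenever
\begin{equation}\label{eq:KK}
\delta(G)\geq\lfloor (n-k+3)/2\rfloor,\qquad\text{that is,}\qquad 2\delta(G)\geq n-k+2,
\end{equation}
and they showed that this would be best possible. R\"odl, Ruci\'nski and Szemer\'edi proved that codegree $(1/2+o(1))n$ suffices~\cite{RRS08}, and by a long argument they settled the case $k=3$ for large $n$~\cite{RRS11}. A proof for all $k$ and large $n$ was announced in 2026 by Letzter, Lang, Ranganathan and Sanhueza-Matamala (see~\cite{Z}).

The known counting results for tight cycles assume that $\delta(G)\geq(1/2+\gamma)n$ for a fixed $\gamma>0$. In this range, Glock, Gould, Joos, K\"uhn and Osthus~\cite{GGJKO} showed that $\Psi(G)=\exp(n\ln n-\Theta(n))$, and Montgomery and Pavez-Sign\'e~\cite{MP} found a simpler proof. It was conjectured in~\cite{GGJKO} that $\Psi(G)\geq(1/2-o(1))^n n!$. After results on cycles with smaller overlaps~\cite{FKS,FHM} and on perfect matchings~\cite{KSW}, Joos and Xie~\cite{JX} confirmed this in the stronger form $\Psi(G)\geq(\delta(G)/n-o(1))^n n!$. The paper~\cite{GGJKO} ends by asking whether its theorem, or even its conjecture, remains true at the exact threshold.

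\subsection{Our main result}
We show that both do, in every uniformity.

\begin{theorem}\label{main}
For all $k\geq2$ and $\eps>0$ there is $n_0$ such that every $k$-graph $G$ on $n\geq n_0$ vertices with $\delta(G)\geq\lfloor (n-k+3)/2\rfloor$ satisfies
\[
\Psi(G)\geq e^{-\eps n}\left(\frac{\delta(G)}{n}\right)^{n} n!.
\]
\end{theorem}

With high probability, the random $k$-graph with edge probability $p=\min\{1,\delta/n+n^{-1/3}\}$ has minimum codegree at least $\delta$ and at most $p^n n!$ tight Hamilton cycles. Together with the construction in~\cite{KK}, this gives the answer for every value of the codegree.

\begin{cor}
Fix $k\geq2$, let $n$ be large and let $\delta\leq n-k+1$ be an integer. The minimum of $\Psi(G)$ over all $n$-vertex $k$-graphs with $\delta(G)\geq\delta$ is $0$ if $2\delta<n-k+2$, and is $(\delta/n+o(1))^n n!$ otherwise.
\end{cor}

Our proof uses no earlier theorem on Hamilton cycles in hypergraphs, so it also proves the Katona--Kierstead conjecture for large $n$. We know the work of Letzter, Lang, Ranganathan and Sanhueza-Matamala only through the report in~\cite{Z}, and we claim no priority for the existence statement.

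\section{Sketch of the proof of Theorem~\ref{main}}

\subsection{Basic notation}
We write $S+v$ for $S\cup\{v\}$ and $S-v$ for $S\setminus\{v\}$, and we treat a tuple as a set when its order is irrelevant. For a $(k-1)$-set $S$, let $N(S)$ be the set of its \emph{neighbours}, that is, of vertices $v$ such that $S+v$ is an edge. A \emph{window} of a sequence consists of $k$ consecutive terms. A \emph{walk} is a sequence of vertices in which every window is an edge, and a \emph{path} is a walk without repeated vertices. All cycles are tight. Juxtaposition denotes concatenation. We write $a\ll b$ if $a$ is sufficiently small in terms of $b$ and $k$.

\subsection{Outline of the argument}
Divide the vertices into halves $A$ and $B$, and take all $k$-sets except those with exactly $j$ vertices in $A$. The codegree is about $n/2$, yet no walk passes from one side of the missing `level' $j$ to the other. In Section~\ref{sec:structure} we show that almost empty levels are the only obstacle to connecting typical $(k-1)$-tuples by many short paths.

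Suppose first that no level near $k/2$ is almost empty (Section~\ref{sec:nonext}). We then work in the component containing the middle levels. An entropy argument shows that this component alone contains enough almost spanning collections of paths. We complete them by the absorbing method of~\cite{RRS08}, counting the choices at every step.

Suppose next that a level near $k/2$ is almost empty (Section~\ref{sec:ext}). The adjacent levels are then almost complete. We show that a single cycle of bounded length, which visits the right levels and meets $A$ and $B$ in suitable numbers of vertices, can be expanded into $(1/2-o(1))^n n!$ Hamilton cycles. The difficulty lies in finding this short cycle. Condition~\eqref{eq:KK} supplies a few edges in the missing level, but we know nothing about their surroundings, so they only yield walks with repeated vertices. Our main new tool is Lemma~\ref{replace}. It states that, outside a bounded set of vertices, a walk can be replaced by a path with the same divisibility properties.

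The emphasis on connectivity, space and divisibility follows~\cite{KM,LS}. Random walks guided by fractional matchings were used to count Hamilton cycles in~\cite{CK,GGJKO,JX}, and entropy bounds for hypergraphs were deduced from the graph case in~\cite{KSW}. Our absorbers combine the two-step absorbers of~\cite{RRRSS} with chains of vertex exchanges as in~\cite{LM}.

\section{Preliminaries}

\subsection{Ultraproducts}
The case $k=2$ is the theorem of Cuckler and Kahn, so fix $k\geq3$. Suppose that for some $\eps$ there is a sequence of counterexamples whose orders tend to infinity. From now on, $G$ is their ultraproduct along a non-principal ultrafilter, $V$ is its vertex set and $n=|V|$. This spares us long hierarchies of constants. We recall the standard facts that we need (see for example~\cite{ES}).

Ultraproducts of finite objects are called \emph{internal}. By \L o\'s's theorem, finite counting and probabilistic arguments apply to them. A number or set is \emph{finite} if its size is bounded by an ordinary integer. We write $O(1)$ for a finite quantity and $o(1)$ for an infinitesimal one. Constants are ordinary real numbers, and tuples have finite length.

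Each $V^r$ carries the Loeb probability measure $\lambda$, which assigns to an internal set $F$ the standard part of $|F|/n^r$. Every measurable set differs from an internal set by a null set. These measures are invariant under permuting coordinates and satisfy Fubini's theorem. A \emph{generic} tuple is one outside a suitable null set. In particular, its entries are distinct and avoid any given finite set. We use the following two principles.
\begin{itemize}
\item \emph{Compactness.} A countable cover of an internal set by internal sets has a finite subcover. Also, an internal function on $V^r$ attains its extremes, so if all its values are infinitesimal, or all are positive and not infinitesimal, then this holds uniformly.
\item \emph{Resampling.} Suppose that a measurable function on a product of non-null subsets of $V$ almost surely keeps its value when any one coordinate is resampled. Then it is constant almost everywhere (a.e.), as one sees by resampling all coordinates in turn.
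\end{itemize}

Let $\alpha\geq1/2$ be the standard part of $\delta(G)/n$, so that $\lambda(N(S))\geq\alpha$ for \emph{every} $(k-1)$-set $S$. By Stirling's formula, we reach a contradiction once we show that
\begin{equation}\label{eq:goal}
\Psi(G)\geq e^{-\eps n}(\alpha n/e)^n\quad\text{for every constant }\eps>0.
\end{equation}

The next lemma is a form of Erd\H{o}s's theorem on complete partite hypergraphs~\cite{E}.

\begin{lemma}[Cloning]\label{clone}
Let $F\subseteq V^r$ be non-null and let $m_1,\dots,m_r$ be ordinary positive integers. Then there is a non-null set of arrays $(x_{i,s})_{i\leq r,\,s\leq m_i}$ all of whose transversals $(x_{1,s_1},\dots,x_{r,s_r})$ lie in $F$.
\end{lemma}
\begin{proof}
By Jensen's inequality, replacing one coordinate by $m$ clones turns a set of measure $a$ into one of measure at least $a^m$. Do this for each coordinate.
\end{proof}

\subsection{Probabilistic tools}
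Let $H$ denote entropy, with natural logarithms. For a random variable $X$ and a positive function $\psi$ on its range, Jensen's inequality gives
\begin{equation}\label{eq:gibbs}
\ln\sum_x \psi(x)\geq H(X)+\ex[\ln \psi(X)].
\end{equation}

\begin{theorem}[{\cite[Theorem 1.3]{CK}}]\label{CK}
Every graph on $N\geq3$ vertices with minimum degree $\delta\geq N/2$ has edge weights $x_e\geq0$ which sum to $1$ at each vertex and satisfy $\sum_e x_e\ln(1/x_e)\geq (N/2)\ln\delta$.
\end{theorem}

Choosing $(u,v)$ with probability $x_{uv}/N$ gives a random ordered edge with uniform marginals and entropy at least $\ln N+\ln\delta$.

We also need the lopsided local lemma~\cite{ESp}, applied as in~\cite{LSz}.

\begin{lemma}\label{LLL}
Suppose that $N$ positions are split into two sets, which are mapped onto two disjoint sets of vertices by independent uniformly random bijections. Consider bad events, each prescribing the vertices in at most $k$ positions. Suppose that the bad events involving any one position or vertex have total probability at most $\zeta\leq1/(8k)$. Then with probability at least $e^{-4\zeta N}$ no bad event occurs.
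\end{lemma}
\begin{proof}
Join two bad events if they share a position or a vertex. Let $E$ be bad, and let $M$ be the event that none of some given non-neighbours of $E$ occurs. Let $E'$ be any other prescription for the positions of $E$. Permute the vertices within the two sets so that $E$ becomes $E'$, fixing all vertices involved in neither. This maps $E\cap M$ injectively into $E'\cap M$, so $\pr[E\mid M]\leq\pr[E]$. The weights $2\pr[E]$ sum to at most $4k\zeta\leq1/2$ over the neighbours of any event. Hence the lopsided local lemma gives the lower bound $\prod_E(1-2\pr[E])\geq e^{-4\zeta N}$.
\end{proof}

\section{Turning walks into paths}\label{sec:walks}

Let $\Gamma$ be a finite abelian group and let $\phi\colon V\to\Gamma$ be internal. A \emph{state} is a pair $(\bs,g)\in V^{k-1}\times\Gamma$, and $g$ is its \emph{label}. For each ordered edge $(v_1,\dots,v_k)$ and each $g$ there is a \emph{step}
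\[
((v_1,\dots,v_{k-1}),\,g)\longrightarrow((v_2,\dots,v_k),\,g+\phi(v_1)).
\]
Thus a walk and an initial label determine a sequence of states. Every step can be undone by taking $k|\Gamma|-1$ further steps cyclically around the same edge.

A measurable set of states is \emph{closed} if a.e.\ step has both or neither of its ends in the set. From any state with distinct entries, the walks of $k-1$ steps have measure at least $2^{1-k}$. Hence a non-null closed set has measure at least $2^{1-k}$, where we use counting measure on $\Gamma$. So the states split into finitely many minimal non-null closed sets, which we call \emph{classes} and take to be internal. Almost every walk of a given finite length stays in one class. Adding $g$ to all labels maps a class $K$ to a class $K+g$, up to a null set.

\begin{lemma}\label{connect}
If $F$ and $F'$ are non-null subsets of a class $K$, then for some finite $r\geq k-1$ there is a non-null set of $r$-step walks from $F$ to $F'$.
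\end{lemma}
\begin{proof}
Let $F_r$ be the set of states which are reached from $F$ by a non-null set of $r$-step walks, and let $F^*=\bigcup_{r\geq k-1}F_r$. By Fubini's theorem, $F^*\cap K$ is non-null, and a.e.\ step starting in $F^*$ ends in $F^*$. Since steps can be undone within the same edge, $F^*$ is closed. So it contains almost all of $K$.
\end{proof}

We now allow walks to use particular vertices, which may be far from generic. Consider a finite word of length at least $2k-2$ whose letters are stars or \emph{named} vertices, and whose first and last $k-1$ letters are stars. It is a \emph{route} from a class $K$ to a class $K'$ if a non-null set of substitutions of vertices for the stars turn it into a walk from a state in $K$ to a state in $K'$. Here each star is a separate variable. By passing to a non-null subset, we may assume that the initial label and the value of $\phi$ at each star do not depend on the substitution. A route is \emph{simple} if no named vertex occurs twice. A generic substitution then gives a path.

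\begin{lemma}\label{routes}
Suppose that there is a route from $K$ to $K'$.
\begin{enumerate}[label=\upshape(\roman*)]
\item By adding stars at both ends, it can be made to start and end in any given non-null subsets of $K$ and $K'$. It can be joined to any route from $K'$ to $K''$ by inserting stars between them.
\item There is a route from $K'$ to $K$ with the same set of named vertices.
\end{enumerate}
\end{lemma}
\begin{proof}
By Fubini's theorem, a non-null set of states in $K'$ occur as the final state for a non-null set of substitutions of the remaining stars. The same holds for initial states. So (i) follows from Lemma~\ref{connect}.

For (ii), undo the steps of the route one by one, starting with the last. This gives a sequence of positions of the original word, in which every window is a rearrangement of an original window. By Lemma~\ref{clone}, we may use a separate clone for each occurrence of each star. Every window, and each of the two end tuples, is then part of a transversal. So we obtain a route from $K'$ to $K$.
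\end{proof}

Write $K\Rightarrow K'$ if for every finite $Y\subseteq V$ there is a simple route from $K$ to $K'$ with no named vertex in $Y$.

\begin{lemma}[Replacement Lemma]\label{replace}
There is a finite set $X\subseteq V$ such that $K\Rightarrow K'$ whenever there is a route from $K$ to $K'$ with no named vertex in $X$. Moreover, $\Rightarrow$ is an equivalence relation which is invariant under translation by $\Gamma$.
\end{lemma}
\begin{proof}
The relation is clearly invariant. It is reflexive by Lemma~\ref{connect}. It is transitive, since we may join simple routes with disjoint sets of named vertices. For each pair with $K\not\Rightarrow K'$, choose a finite set containing a named vertex of every simple route from $K$ to $K'$. Let $X$ be the union of these sets. Then the first assertion holds for simple routes.

For a general route avoiding $X$, we use induction on the size of its set $Z$ of named vertices. We may assume that $Z\neq\emptyset$. Call a block of $k-1$ consecutive positions a \emph{cut} if some vertex of $Z$ does not occur in it. Number the cuts $0,\dots,r$ from left to right, noting that the first and last blocks are cuts. Two consecutive occurrences of a named vertex are at least $k$ positions apart, so there is a cut strictly between them. Hence the subword from the start of cut $i$ to the end of cut $i+1$ repeats no named vertex.

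Given a substitution, let $\sigma_i$ be the state at cut $i$. By the codegree condition, a non-null set of $(k-1)$-step walks lead from $\sigma_i$ to some class $K_i^+$. Similarly, a non-null set of such walks lead from some class $K_i^-$ to $\sigma_i$. For generic substitutions we have $K_0^-=K$ and $K_r^+=K'$. Restrict to a non-null set of substitutions on which all these classes are constant.

Add $k-1$ stars at each end of the subword from cut $i$ to cut $i+1$. By Fubini's theorem this gives a simple route from $K_i^-$ to $K_{i+1}^+$, so $K_i^-\Rightarrow K_{i+1}^+$. Doing the same with cut $i$ alone gives a route from $K_i^-$ to $K_i^+$ with fewer than $|Z|$ named vertices. Lemma~\ref{routes}(ii) and the induction hypothesis show that $K_i^+\Rightarrow K_i^-$. Altogether,
\[
K=K_0^-\Rightarrow K_1^+\Rightarrow K_1^-\Rightarrow K_2^+\Rightarrow\dots\Rightarrow K_r^+=K'.
\]
Finally, symmetry follows from the first assertion and Lemma~\ref{routes}(ii).
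\end{proof}

\section{The structure of the classes}\label{sec:structure}

A \emph{bisection} is a partition of $V$ into two internal \emph{sides} $A$ and $B$ of measure $1/2$. A \emph{box} is a product of sides, and we identify it with a word in the letters $A$ and $B$. The \emph{type} of a set or tuple is the number of its vertices in $A$, and the type of a word is its number of letters $A$. For $0\leq i\leq k$, \emph{level} $i$ consists of the $k$-sets of type $i$. It is \emph{null} if almost none of them are edges, and \emph{full} if almost all are. If a level is null, then the codegree condition shows that $\alpha=1/2$ and that the adjacent levels are full.

In this section and the next, take $\Gamma=\bZ_k$ and $\phi\equiv1$. Index the coordinates of $V^k$ modulo $k$. Identify the state $(\bs,g)$ with the \emph{line} in $V^k$ on which coordinate $g+i$ equals $s_i$ for $1\leq i<k$, and coordinate $g$ is free. A set of lines is closed precisely when, for a.e.\ ordered edge, it contains all or none of the $k$ lines through that edge. We call the class of a line its \emph{colour}, and give a.e.\ ordered edge the colour of its lines. The description above is symmetric, so permuting the coordinates permutes the colours. Let $\chi(\bs)$ be the colour of the line $\{\bs\}\times V$.

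\begin{lemma}\label{structure}
There is a bisection such that $\chi$ is a.e.\ constant on each box of $V^{k-1}$. Moreover, suppose that two boxes of types $j-1$ and $j$ differ in one coordinate and have different colours. Then level $j$ is null, or both levels $j-1$ and $j+1$ are null.
\end{lemma}
\begin{proof}
Throughout the proof we ignore null sets and the order of the two sides.

Consider the plane $\{T\}\times V^2$ for a generic $T\in V^{k-2}$, and let $L(T)\subseteq V^2$ be its set of edges. If a colour occurs on a non-null set of lines in one direction of the plane, then it occurs on at least half of the lines in the other direction. So either $\chi(T,\cdot)$ is constant, or there are exactly two colours, each on half of the lines in each direction. In the second case we say that $T$ \emph{splits}. There are then bisections $\{A,B\}$ and $\{A',B'\}$ such that $L(T)$ consists of $A\times A'$ in one colour and $B\times B'$ in the other. As $L(T)$ is symmetric, the two bisections coincide. We denote this bisection by $\beta(T)$. Thus
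\begin{equation}\label{eq:links}
L(T)=A^2\cup B^2\qquad\text{or}\qquad L(T)=(A\times B)\cup(B\times A).
\end{equation}
If almost no $T$ splits, then $\chi$ is constant by symmetry and resampling, and any bisection will do. So assume otherwise.

Let $T_0\in V^{k-3}$ be generic, and suppose that $(T_0,z)$ splits for a non-null set of $z$. Take a generic such $z$, with $A,B,A',B'$ as above. By symmetry, the edges $(T_0,x,y,z)$ with $(x,y)\in A\times A'$ have a single colour. So $\chi(T_0,\cdot,\cdot)$ is constant on $A\times A'$, and likewise on $B\times B'$. As a function of either variable, $\chi(T_0,x,y)$ is constant or takes two values on sets of measure $1/2$. Being constant on one side, it is therefore constant on the other. By resampling, $\chi(T_0,\cdot,\cdot)$ is constant on $A\times B'$ and on $B\times A'$ as well. We conclude the following.
\begin{itemize}
\item[$(*)$] The set of $x$ for which $(T_0,x)$ splits is $A$, $B$ or $V$, and $\beta(T_0,x)=\{A,B\}$ for these $x$.
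\end{itemize}
By symmetry, this holds whichever of the $k-2$ coordinates is varied.

For a bisection $\beta$, let $\cT_\beta$ be the set of splitting $T$ with $\beta(T)=\beta$. By $(*)$ and resampling, $\cT_\beta$ is a union of boxes of $\beta$. Changing one coordinate at a time, $(*)$ also shows that $\lambda(\cT_{\beta(T)})\geq2^{2-k}$ for a.e.\ splitting $T$. Sides of two different bisections always meet in positive measure, and hence so do their boxes. Since the sets $\cT_\beta$ are disjoint, only one of them is non-null. For this bisection, $\chi$ is unchanged when a coordinate is resampled within its side. So $\chi$ is constant on boxes.

For the last assertion, we may assume that the two boxes differ in the last coordinate. Then a.e.\ $T$ in some box of type $j-1$ splits. Let $x$ be a coordinate of $T$, and let $y,y'$ be generic vertices on the same side as $x$. The first option in~\eqref{eq:links} holds if and only if $T+y+y'$ is an edge, and this condition is symmetric in $x$ and $y$. By resampling, the same option holds throughout the box. The first makes level $j$ null, and the second makes levels $j\pm1$ null.
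\end{proof}

Fix a bisection $(A,B)$ as in Lemma~\ref{structure}. We call $G$ \emph{extremal} if some level $j$ with $|j-k/2|\leq1$ is null.

\section{Counting in the non-extremal case}\label{sec:nonext}

In this section we assume that $G$ is not extremal. Let $[p,q]$ be the maximal interval of non-null levels containing those within distance $1$ of $k/2$. Then $p<k/2<q$. Let $\cS\subseteq V^{k-1}$ be the union of the boxes with type in $[p-1,q]$.

By Lemma~\ref{structure}, two boxes of $\cS$ which differ in one coordinate have the same colour. Any two boxes of $\cS$ are linked by a sequence of such changes, so $\chi$ is constant on $\cS$. By symmetry, each $\cS\times\{g\}$ has a single colour, and the edges of type $p$ show that these colours agree. Levels $p-1$ and $q+1$ are null if they exist, so $\cS\times\bZ_k$ is closed. Hence \emph{$\cS\times\bZ_k$ is a class}.

\subsection{Connecting and absorbing}
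Let $\cS^*$ be the internal set of those $\bs\in V^{k-1}$ for which $\bs\bt$ is a walk for at least $2^{-k}n^{k-1}$ tuples $\bt\in\cS$, and $\bt\bs$ is a walk for at least $2^{-k}n^{k-1}$ tuples $\bt\in\cS$. It contains almost all of $\cS$. A path is \emph{good} if its first $k-1$ and its last $k-1$ vertices form tuples in $\cS^*$. Almost every walk whose windows have types in $[p,q]$ is a good path. A good path $Q$ \emph{absorbs} a set $Z$ disjoint from it if some path with vertex set $V(Q)\cup Z$ has the same first $k-1$ and last $k-1$ vertices as $Q$, in the same order.

\begin{lemma}\label{absorb}
There are constants $\ell$ and $c>0$ with the following properties.
\begin{enumerate}[label=\upshape(\roman*)]
\item For all disjoint $\bs,\bs'\in\cS^*$ and $\ell\leq r<\ell+k$, there are at least $cn^r$ tuples $\bx\in V^r$ such that $\bs\bx\bs'$ is a path.
\item Every $k$-set is absorbed by at least $cn^\ell$ good paths on $\ell$ vertices.
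\end{enumerate}
\end{lemma}
\begin{proof}
By compactness, it suffices to consider a single pair $\bs,\bs'$ or a single $k$-set, and to find a non-null set of such objects of every sufficiently large finite length.

For (i), apply Lemma~\ref{connect} to the tuples of $\cS$ which can follow $\bs$, with label $0$, and those which can precede $\bs'$, with any given label. This gives a suitable $r\geq2k-2$ in each residue class modulo $k$. Repeating a window of $\bx$ and cloning increases $r$ by $k$.

For (ii), write $u\sim v$ if $u,v\in N(\bs)$ for a non-null set of $\bs\in\cS$. By cloning, there is then a non-null set of pairs $(\bs,\bs')$ such that both $\bs u\bs'$ and $\bs v\bs'$ are good paths. Fix any vertex $v$ and put
\[
D_1(v)=\{u: u\sim v\},\qquad D_{r+1}(v)=\{u:\lambda(\{z\in D_r(v):z\sim u\})>0\},\qquad D=\bigcup_{r\geq1} D_r(v).
\]
We claim that $\lambda(D)=1$. Since $\cS$ contains all tuples of two consecutive types, $v\in N(\bs)$ for a non-null set of $\bs\in\cS$. So $D_1(v)$ is non-null by Fubini's theorem. Almost no pair $z\sim u$ has $z\in D$ and $u\notin D$. Hence, for a.e.\ $\bs\in\cS$, almost all or almost none of $N(\bs)$ lies in $D$. It follows that on a.e.\ line of the class $\cS\times\bZ_k$, almost all or almost none of the edges have their first coordinate in $D$. (This is trivial unless the first coordinate is the free one.) The lines of the first kind form a non-null closed set, and so make up the whole class. This proves the claim.

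Now consider a $k$-set $\{v_1,\dots,v_k\}$. By cloning edges of type $p$, we find a non-null set of triples $(\bp,\bu,\bp')$ of $k$-tuples such that $\bp\bp'$ and $\bp\bu\bp'$ are good paths. By the claim, we may assume that $u_i\in D_{r_i}(v_i)$ for each $i$, with $r_1,\dots,r_k$ fixed. For each $i$, working backwards from $u_i$, choose a chain $v_i=z_0\sim z_1\sim\dots\sim z_{r_i}=u_i$. For each $1\leq h\leq r_i$, choose a good path $\bs z_h\bs'$ in which $z_h$ can be replaced by $z_{h-1}$. Join all these paths and $\bp\bp'$ into one path, using (i). Each choice is made from a non-null set, so we obtain a non-null set of good paths. Each of them absorbs the $k$-set: replace every $z_h$ by $z_{h-1}$, and insert $\bu$ between $\bp$ and $\bp'$. Finally, by the definition of $\cS^*$, these paths can be extended by any number $r\geq k-1$ of vertices in a non-null set of ways, remaining good.
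\end{proof}

\subsection{Counting short paths}
The following lemma concerns ordinary finite $k$-graphs. A \emph{weighting} of a set $W$ is a function $w\colon W\to(0,\infty)$ with $\prod_{v\in W}w(v)=1$. For a tuple $\bx$ we put $w(\bx)=\prod_i w(x_i)$.

\begin{lemma}\label{weighted}
Let $1/N\ll\eta\ll\eps$, let $1/2\leq\alpha\leq1$ and let $L\geq k$. Let $F$ be a $k$-graph on $N$ vertices with $\delta(F)\geq(\alpha-\eta)N$, and let $w$ be a weighting of $V(F)$. Then the walks on $L$ vertices in $F$ have total weight at least $(e^{-\eps}\alpha N)^L$.
\end{lemma}
\begin{proof}
We first construct a random ordered edge $X=(X_1,\dots,X_k)$ with
\begin{equation}\label{eq:edge}
H(X)\geq k\ln N+\ln\alpha-\eps\qquad\text{and}\qquad\ex[\ln w(X)]\geq0.
\end{equation}
Let $M$ consist of the $\gamma N:=\lceil7\eta N\rceil$ vertices of largest weight. Choose $X_1$ uniformly from $M$ with probability $k\gamma$, and uniformly from the complement of $M$ otherwise. Then $H(X_1)\geq\ln N-k\gamma\ln k$. Choose $X_2,\dots,X_{k-2}$ in turn, uniformly among the unused vertices.

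Consider the graph of pairs which complete these $k-2$ vertices to an edge. Add $\lceil3\eta N\rceil$ new vertices adjacent to all others. The resulting graph has $N'$ vertices, where $N\leq N'\leq(1+4\eta)N$, and minimum degree at least $\max\{N'/2,\alpha N\}$. Let $Y$ be the random ordered edge given by Theorem~\ref{CK}. It avoids the new vertices with probability $\pi\geq1-7\eta$. Let $Y'$ be $Y$ conditioned on this event, and put $(X_{k-1},X_k)=Y'$. Writing $h$ for the binary entropy function, we have
\[
\ln N'+\ln(\alpha N)\leq H(Y)\leq h(\pi)+\pi H(Y')+2(1-\pi)\ln N'.
\]
Hence $2\ln N'-H(Y')\leq(\ln(N'/(\alpha N))+h(\pi))/\pi\leq\ln(1/\alpha)+\eps/2$. The chain rule now gives the first part of~\eqref{eq:edge}.

Let $a$ and $b$ be the averages of $\ln w$ on $M$ and on its complement, so that $\gamma a+(1-\gamma)b=0$. For $i\geq2$, the vertex $X_i$ takes each value with probability at most $1/((1-\gamma)N)$, and so $\ex[\ln w(X_i)]\geq b$. Therefore $\ex[\ln w(X)]\geq k\gamma a+(1-k\gamma)b+(k-1)b=0$.

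Permuting the coordinates of $X$ uniformly at random preserves~\eqref{eq:edge}, so we may assume that its law is symmetric. Extend $X$ to a random walk on $L$ vertices, choosing each new vertex according to the law of $X_k$ given $X_1,\dots,X_{k-1}$. Every window then has the law of $X$. Each new vertex has conditional entropy at least $H(X)-(k-1)\ln N\geq\ln(\alpha N)-\eps$. So the walk has entropy at least $L(\ln(\alpha N)-\eps)$, and the expected logarithm of its weight is non-negative. Now apply~\eqref{eq:gibbs}.
\end{proof}

We next show that the good paths alone carry almost as much weight. Call an internal set $W\subseteq V$ \emph{$\eta$-typical} if $\lambda(W)>0$ and $|D\cap W|/|W|$ is within $\eta$ of $|D|/n$ whenever $D=A$ or $D=N(S)$ for a $(k-1)$-set $S$.

\begin{lemma}\label{goodweight}
Let $\eta,1/L\ll\eps$ be constants with $k\mid L$. Let $W$ be $2\eta$-typical, and let $w$ be an internal weighting of $W$ which is bounded by a constant. Then the total weight $\Sigma$ of the good paths on $L$ vertices in $W$ is at least $(e^{-2\eps}\alpha|W|)^L$.
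\end{lemma}
\begin{proof}
A null internal set of $L$-tuples has weight $o(|W|^L)$. If $[p,q]=[0,k]$, then the assertion follows from Lemma~\ref{weighted} applied to $G[W]$. So suppose otherwise, in which case $\alpha=1/2$.

Let $w_A$ and $w_B$ be the sums of $w$ over $A\cap W$ and $B\cap W$. By symmetry, assume that $w_A\geq w_B$. The $L$-tuples which follow a given $k$-periodic word with windows of type $i$ have total weight
\[
z_i=\bigl(w_A^{i/k}w_B^{1-i/k}\bigr)^L,
\]
and this is non-decreasing in $i$. If $q<k$, then level $q$ is full, so $\Sigma\geq z_q-o(|W|^L)$. Put $a=|A\cap W|/|W|$ and note that $a\leq q/k$. The inequality of arithmetic and geometric means gives
\[
z_q^{1/L}\geq w_A^aw_B^{1-a}\geq a^a(1-a)^{1-a}|W|\geq|W|/2,
\]
as required.

It remains to treat the case where $q=k$ and $p>0$. Now level $p$ is full, so $\Sigma\geq z_p-o(|W|^L)$. Let $F$ consist of the edges of $G[W]$ of type greater than $p$, together with all $k$-subsets of $W$ of types $p,p-2,p-4,\dots$. Then $\delta(F)\geq(1/2-3\eta)|W|$. The types of consecutive windows differ by at most one. So in a walk of $F$, either all windows have type at least $p$, or all have the same type $i<p$. Almost all walks of the first kind are good paths of $G$. Those of the second kind follow one of at most $2^k$ periodic words. By Lemma~\ref{weighted},
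\[
(e^{-\eps}|W|/2)^L\leq\Sigma+2^kz_p+o(|W|^L)\leq(2^k+1)\Sigma+o(|W|^L).
\]
This suffices, since $1/L\ll\eps$.
\end{proof}

\begin{lemma}\label{tiling}
Let $1/L\ll\rho\ll\eta\ll\eps\leq1$ be constants with $k\mid L$. Let $U\subseteq V$ be internal with $|U|\geq(1-\eta)n$, and let $b=\lfloor(1-\rho)|U|/L\rfloor$. Then there are at least $e^{-5\eps n}\alpha^n(n/e)^{bL}$ sequences of $b$ disjoint good paths on $L$ vertices in $U$.
\end{lemma}
\begin{proof}
Let $\theta=e^{-40L/\rho}$. For $\bx\in V^L$, put $\psi(\bx)=1$ if $\bx$ is a good path, and $\psi(\bx)=\theta$ otherwise. Given an internal $W$ with $|W|\geq\rho n/4$, minimise
\[
\Phi(w)=\sum_{\bx\in W^L}\psi(\bx)w(\bx)
\]
over all internal weightings of $W$. The minimum $\Phi_W$ is attained, since $\Phi(w)\geq\theta(\sum_v w(v))^L$. At the minimum, $w(v)\,\partial\Phi/\partial w(v)$ does not depend on $v$. The partial derivatives are within a factor $1/\theta$ of each other, so $\theta\leq w\leq1/\theta$. We always have $\Phi_W\geq\theta|W|^L$. If $W$ is $2\eta$-typical, then $\Phi_W\geq(e^{-2\eps}\alpha|W|)^L$ by Lemma~\ref{goodweight}.

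Under the distribution $\psi(\bx)w(\bx)/\Phi_W$, each vertex of $W$ occurs $L/|W|$ times in expectation, and some vertex is repeated with probability $O(1/n)$. Let $X_W$ have this distribution conditioned on having no repetition. Then $\ex[\ln w(X_W)]=O(1/n)$, and hence
\begin{equation}\label{eq:onestep}
H(X_W)+\ex[\ln\psi(X_W)]=\ln\Phi_W+O(1/n).
\end{equation}
Moreover, $\ex|X_W\cap D|=L|D\cap W|/|W|+O(1/n)$ for every internal set $D$.

Start with $W_0=U$, and let $W_{s+1}=W_s\setminus X_{W_s}$ for $s<b':=\lfloor(1-\rho/2)|U|/L\rfloor$. For each $D$, the ratio $|D\cap W_s|/|W_s|$ changes by $O(1/n)$ in one step, and the conditional expectation of the change is $O(1/n^2)$. The set $U$ is $\eta$-typical. By Azuma's inequality and a union bound, all $W_s$ are $2\eta$-typical with probability $1-o(1)$. Also, $\prod_{s<b'}|W_s|^L\geq|U|!/(|U|-b'L)!\geq(|U|/e)^{b'L}$. So~\eqref{eq:gibbs}, \eqref{eq:onestep} and the chain rule give
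\[
\sum_{(\bx_1,\dots,\bx_{b'})}\ \prod_{s=1}^{b'}\psi(\bx_s)\geq e^{-3\eps n}\alpha^n(n/e)^{b'L},
\]
where the sum is over the sequences of $L$-tuples in $U$ with no repeated vertex.

The sequences with fewer than $b$ good paths contribute at most $\theta^{b'-b}n^{b'L}\leq e^{-10n}n^{b'L}$, which is less than half of this bound. A given sequence of $b$ good paths is a subsequence of at most $2^{b'}n^{(b'-b)L}$ of the other sequences. Dividing by this number proves the lemma.
\end{proof}

\subsection{Completing the cycles}

\begin{lemma}\label{nonext}
If $G$ is not extremal, then~\eqref{eq:goal} holds.
\end{lemma}
\begin{proof}
Let $\ell$ and $c$ be as in Lemma~\ref{absorb}, and choose constants $1/L\ll\rho\ll\beta\ll\eta\ll\eps,c,1/\ell$ with $k\mid L$. Fix a set $R$ of $\lfloor\rho n\rfloor$ vertices which contains at least $c(\rho n)^r/2$ of the tuples $\bx$ in each instance of Lemma~\ref{absorb}(i). A random set has this property by Azuma's inequality.

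Choose $t=\lfloor\beta n\rfloor$ disjoint good paths on $\ell$ vertices outside $R$, one after another, each uniformly among those available. At each step, any given $k$-set is absorbed by at least $cn^\ell/2$ available paths. So with probability at least $1/2$, every $k$-set is absorbed by at least $ct/4$ of the chosen paths. Keep only these outcomes. Join the $t$ paths in order, using $\ell$ new vertices outside $R$ for each connection. We obtain a good path $P$ on $(2t-1)\ell$ vertices in at least $\frac12(c/2)^{2t}n^{|P|}$ ways.

Next choose $b$ good paths in $U=V\setminus(R\cup V(P))$ as in Lemma~\ref{tiling}. Join $P$ and these paths, in order, into a cycle $C_0$, using vertices of $R$. Each connection uses $\ell$ vertices, except that the last uses between $\ell$ and $\ell+k-1$, so that the set $Z=V\setminus V(C_0)$ has size $z$ divisible by $k$. As $1/L\ll\rho$, a connection with $r$ vertices can always be made in at least $c(\rho n)^r/4$ ways. Note that $z\leq3\rho n$. Regard $C_0$ as a sequence starting with $P$. The lengths of its pieces do not depend on our choices, so different choices give different sequences. Thus there are at least $e^{-6\eps n}\alpha^n(n/e)^{n-z}$ possibilities for $C_0$.

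Finally, partition $Z$ into $k$-sets, and assign to each a different one of the $t$ paths which absorbs it. Since $ct/4\geq z/k$, each partition has at least $(z/k)!$ assignments. So there are at least $z!/k!^{z/k}$ choices in this step, and each gives a Hamilton cycle. All our choices can be recovered from this cycle, its starting point and direction, the set $Z$, and the original order of the vertices within each of the $t$ paths. Hence
\[
\Psi(G)\geq\frac{e^{-6\eps n}\alpha^n(n/e)^{n-z}\,z!}{k!^{z/k}\cdot2n\binom nz\,\ell!^{\,t}}\geq e^{-7\eps n}(\alpha n/e)^n.\qedhere
\]
\end{proof}

\section{Counting in the extremal case}\label{sec:ext}

From now on $G$ is extremal, so $\alpha=1/2$. We may exchange the names of $A$ and $B$. We may also move a null internal set of vertices between them, which does not affect whether a level is null or full.

\subsection{Expanding a short cycle}
A set $R$ \emph{fits} level $i$ if it is contained in a $k$-set of type $i$. In this case, let $d_i(R)$ be the relative measure of those tuples in $A^{i-|R\cap A|}\times B^{k-i-|R\cap B|}$ which complete $R$ to an edge. If $|R|=k$, then $d_i(R)$ is $1$ for an edge and $0$ for a non-edge. Averaging over the $(k-1)$-sets of type $i$ containing $R$ gives
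\begin{equation}\label{eq:adjacent}
d_i(R)+d_{i+1}(R)\geq1\quad\text{if $R$ fits both level $i$ and level $i+1$.}
\end{equation}
Call $R$ \emph{$i$-regular} if it fits level $i$ and $d_i(R')=1$ for all $R'\subseteq R$. By Fubini's theorem, each of the properties $d_i(R)=0$ and $d_i(R)=1$ is preserved when generic vertices are added, as long as the set still fits level $i$. Hence the same is true of being $i$-regular. If level $i$ is full, then by Markov's inequality every box fitting level $i$ consists of $i$-regular tuples apart from a null \emph{internal} set.

For a vertex $v$, let $e_i(v)$ be the relative measure of those tuples in $A^i\times B^{k-1-i}$ which form an edge with $v$. Let $1\leq i\leq k-1$. Then $d_i(v)=e_{i-1}(v)$ for $v\in A$ and $d_i(v)=e_i(v)$ for $v\in B$. The codegree condition gives $e_{i-1}(v)+e_i(v)\geq1$. We call the bisection \emph{$i$-adapted} if $d_i(v)>0$ for every vertex $v$. If level $i$ is full, we can make the bisection $i$-adapted by moving all vertices $v$ for which less than a third of the $k$-sets of type $i$ containing $v$ are edges. These form a null internal set.

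A \emph{port} of level $i$ is a path $\bu\bu'$, where $\bu$ and $\bu'$ are $i$-regular $k$-tuples in the same box. We shall build finite cycles with ports as follows. Take a finite cyclic word in $A$ and $B$, in which some positions are filled with distinct vertices of the indicated sides. Suppose that in each window, either the filled part is an edge, or it is $i$-regular, where $i$ is the type of the window. Then filling the other positions generically gives a cycle. Any two consecutive equal unfilled blocks of length $k$ become a port.

\begin{lemma}[Expansion Lemma]\label{expand}
Let $C$ be a finite cycle with disjoint ports of levels $i_1,\dots,i_s$, where $1\leq i_1\leq k-1$ and the bisection is $i_1$-adapted. Suppose that
\[
(|A\setminus C|,|B\setminus C|)=\sum_{h=1}^s r_h\,(i_h,k-i_h)
\]
for non-negative, possibly infinite, integers $r_h$, where $r_1/n$ is not infinitesimal. Then~\eqref{eq:goal} holds.
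\end{lemma}
\begin{proof}
In the middle of the $h$th port, insert $r_h$ unfilled copies of the word of its box. This gives a cyclic word of length $n$ with $|A|$ letters $A$ and $|B|$ letters $B$. We count the ways of filling it.

The levels $i_h$ are full. So there is a null internal set $Y\subseteq V\setminus C$ such that every vertex outside $Y\cup C$ is regular for each of these levels which it fits. In the first inserted stretch, reserve $|Y\cap A|$ letters $A$ and $|Y\cap B|$ letters $B$, at distance at least $4k$ from each other and from the ends of the stretch. Place $Y$ in these positions, in any of $|Y\cap A|!\,|Y\cap B|!$ ways. For each $v\in Y$ in turn, fill the $k-1$ positions on either side of $v$ with $i_1$-regular tuples $\bs,\bs'$ of unused vertices, so that $\bs v\bs'$ is a path. We take these tuples from a fixed internal set of regular tuples as above. Since $d_{i_1}(v)>0$, cloning and compactness give at least $cn^{2k-2}$ choices each time, for a constant $c>0$.

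Fill the remaining $N_A$ letters $A$ and $N_B$ letters $B$ by random bijections. Here $N_A$ and $N_B$ are both $n/2+o(n)$. For each window which is not yet filled, and each way of completing it to a non-edge, we have a bad event. The filled part of such a window is empty, or lies in one half of a port, or lies in one of the tuples $\bs,\bs'$. In each case it is regular for the type of the window. So the bad events of one window, and hence those involving one position, have total probability $o(1)$.

Now consider an unused vertex $v$. Only $o(n)$ windows contain a filled position, and each receives $v$ with probability $O(1/n)$. Since $v\notin Y$, each of the other windows receives a non-edge containing $v$ with probability $o(1/n)$. So Lemma~\ref{LLL} applies with $\zeta=o(1)$. Each Hamilton cycle arises at most $2n$ times, and therefore
\[
\Psi(G)\geq e^{-o(n)}\,|Y\cap A|!\,|Y\cap B|!\,(cn^{2k-2})^{|Y|}\,N_A!\,N_B!\geq e^{-o(n)}\Bigl(\frac{n}{2e}\Bigr)^n.
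\]
In the last step we used that $y!=e^{-o(n)}n^y$ for $y=o(n)$, and that $(2k-1)|Y|+N_A+N_B=n-|C|$.
\end{proof}

\subsection{Crossing a null level}
Let $1\leq j\leq k-1$. There are two ways of passing from level $j-1$ to level $j+1$. The first uses a single vertex. Call $x$ a \emph{$j$-pivot} if $e_{j-1}(x)>0$ and $e_j(x)>0$.

\begin{lemma}\label{pivot}
Let $x$ be a $j$-pivot. Take two boxes of $V^{k-1}$ which differ in one coordinate and have types $j-1$ and $j$, in either order. Then $\bs x\bs'$ is a path for a non-null set of pairs $(\bs,\bs')$ in their product.
\end{lemma}
\begin{proof}
By cloning, it suffices to show that $N(T+x)$ meets both sides in positive measure for a non-null set of $T\in A^{j-1}\times B^{k-1-j}$. Suppose not. Then for a.e.\ $T$, the set $N(T+x)$ equals $A$ or $B$ up to a null set. Let $y$ be a coordinate of $T$, and let $y'$ be generic on the same side. Then $N(T+x)$ is this side if and only if $T+y'+x$ is an edge, and this is symmetric in $y$ and $y'$. By resampling, $N(T+x)$ is the same side for a.e.\ $T$. So $e_{j-1}(x)=0$ or $e_j(x)=0$, a contradiction.
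\end{proof}

We identify a word in $\{A,B\}^k$ with the subset of $\bZ_k$ where its letters $A$ stand. For any integers $\ell$ and $0\leq i\leq k$,
\begin{equation}\label{eq:shift}
\text{there is }P\subseteq\bZ_k\text{ with }|P|=i\text{ and }|P\cup(P-\ell)|\leq i+1,
\end{equation}
where $P-\ell$ is a translate. Indeed, take some cosets of the subgroup generated by $\ell$, together with a progression of difference $\ell$ in one further coset.

For the second way, let $f$ be a $k$-set of type $j$, with vertices $a\in f\cap A$ and $b\in f\cap B$ such that $f-a$ is $(j-1)$-regular and $f-b$ is $(j+1)$-regular. A \emph{$j$-bridge} is either such a set $f$ which is an edge, or such a set $f$ together with a common neighbour $x$ of $f-a$ and $f-b$. We say that objects of some kind are \emph{abundant} if for every finite set of vertices there is one avoiding that set.

Let $\Lambda$ be the lattice generated by $(j-1,k-j+1)$ and $(j+1,k-j-1)$. We now take $\Gamma=\bZ^2/\Lambda$, with $\phi=(1,0)$ on $A$ and $\phi=(0,1)$ on $B$. For a vertex set $C$, let $\phi(C)=\sum_{v\in C}\phi(v)$. The group $\Gamma$ has order $2k$. Adding the two coordinates maps it onto $\bZ_k$, with kernel $\Gamma_0=\{0,(1,-1)\}$. Note that $(j,k-j)=(1,-1)$ in $\Gamma$, and that replacing $j$ by $j-2$ does not change $\Lambda$.

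\begin{lemma}\label{bridges}
Let $J\subseteq\{1,\dots,k-1\}$ be $\{j\}$ or $\{j-2,j\}$. Suppose that $i$-bridges are abundant for each $i\in J$. Then for every $g\in\Gamma$ there is a finite cycle $C$ with $\phi(C)=g$ which has disjoint ports of all the levels $i\pm1$ with $i\in J$.
\end{lemma}
\begin{proof}
These levels are full, by the definition of a bridge. Let $P\in\{A,B\}^k$ be a word whose type is one of them, so that $\phi(P)=0$. Let $P^-$ consist of its first $k-1$ letters. Any two generic tuples in the box $P^-$ are joined by a $k$-step walk following $P$. So almost all of $P^-\times\{0\}$ lies in one class $K_P$. We claim that all the classes $K_P+g$ are equivalent under $\Rightarrow$.

Let $i\in J$ and let $P\subseteq Q\subseteq\bZ_k$ have sizes $i-1$ and $i+1$. Take an $i$-bridge avoiding the set $X$ of Lemma~\ref{replace}. Arrange the vertices of $f-a-b$ in the positions outside $Q\setminus P$, following the letters of $P$. Let $[y,z]$ be the block obtained by putting $y$ and $z$ in the two remaining positions. According to the kind of bridge, consider the word
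\[
P\ [b,B]\ [b,a]\ [A,a]\ Q\ Q^-\qquad\text{or}\qquad P\ [b,B]\ [b,x]\ [a,x]\ [a,A]\ Q\ Q^-,
\]
where each letter $A$ or $B$ is a star, to be filled from that side. Consecutive bracketed blocks differ in one position. So every window is an edge of the bridge, or a generic extension of a subset of $f-a$ to level $i-1$, or a generic extension of a subset of $f-b$ to level $i+1$. Hence the word is a route from $K_P$ to $K_Q+g'$ for some $g'$. Its number of steps is divisible by $k$, so $g'\in\Gamma_0$.

The word contains a block of named vertices which has type $i$, namely $[b,a]$ or one of $[b,x]$ and $[a,x]$. Repeating this block adds $(1,-1)$ to $g'$. By Lemma~\ref{replace}, we have $K_P\Rightarrow K_Q+g'$ for both $g'\in\Gamma_0$. The inclusion graph between the $(i-1)$-subsets and the $(i+1)$-subsets of $\bZ_k$ is connected. So all the classes $K_P+g'$ with $g'\in\Gamma_0$ are equivalent.

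Let $P'$ be obtained from $P$ by moving its first letter to the end. A single step shows that $K_P=K_{P'}+g_1$, where $g_1$ is $(1,0)$ or $(0,1)$. Hence $K_P\Rightarrow K_P+g_1$. As $g_1$ and $\Gamma_0$ generate $\Gamma$, the claim follows.

Now choose words $P_1,\dots,P_s$, one for each required level, and let $P_{s+1}=P_1$. By the claim and Lemma~\ref{routes}(i), there are disjoint finite paths $W_1,\dots,W_s$ such that $W_h$ leads from a generic tuple in $P_h^-$ to a generic tuple in $P_{h+1}^-$. We can arrange that $W_1$ adds $g$ to the label and that the others add $0$. After each $W_h$, write the last letter of $P_{h+1}$ and two further copies of $P_{h+1}$. Filling the resulting cyclic word generically gives the required cycle.
\end{proof}

The next lemma is the first of two places where we need the exact bound~\eqref{eq:KK}.

\begin{lemma}\label{cross}
Suppose that level $j$ is null, where $1\leq j\leq k-1$. Then for every $g\in\Gamma$ there is a finite cycle $C$ with $\phi(C)=g$ which has disjoint ports of levels $j-1$ and $j+1$.
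\end{lemma}
\begin{proof}
Suppose first that there is at most one $j$-pivot. Let $Y$ be finite. Take a generic $k$-set $f$ of type $j$, with $a\in f\cap A$ and $b\in f\cap B$. Then $f$ avoids $Y$, the set $f-a$ is $(j-1)$-regular, and $f-b$ is $(j+1)$-regular. Moreover, a vertex of $Y$ which is a neighbour of both these sets must be a $j$-pivot. As $f$ is not an edge, both neighbourhoods lie in $V\setminus f$. By~\eqref{eq:KK},
\[
|N(f-a)\cap N(f-b)|\geq2\delta(G)-(n-k)\geq2.
\]
So some common neighbour lies outside $Y$. Thus $j$-bridges are abundant, and Lemma~\ref{bridges} applies.

Now suppose that $x$ and $x'$ are distinct $j$-pivots. Choose a finite $\ell\geq20k$ congruent modulo $k$ to the coordinate sum of $g$. By~\eqref{eq:shift}, there are $P,Q\subseteq\bZ_k$ of sizes $j-1$ and $j+1$ with $P\cup(P-\ell)\subseteq Q$. Translate both so that $0\in Q\setminus(P-\ell)$. We form a cyclic word with positions $0,\dots,\ell-1$. Put $x$ in position $0$. Put $x'$ in a position $z$ within distance $k$ of $\ell/2$ whose residue lies in $Q\setminus P$. A position between $0$ and $z$ gets the letter $A$ if and only if its residue is in $Q$. A position after $z$ gets the letter $A$ if and only if its residue is in $P$.

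The $k-1$ letters before $x$ and the $k-1$ letters after it are given by $P-\ell$ and $Q\setminus\{0\}$. Those before and after $x'$ are given, up to a common translation, by $Q\setminus\{z\}$ and $P$. In both cases Lemma~\ref{pivot} applies, so we can fill these positions with generic tuples that make all windows through $x$ or $x'$ edges. All other windows have type $j\pm1$. Hence we obtain a cycle of length $\ell$ with the required ports.

Moving $z$ to the next position with residue in $Q\setminus P$ increases the number of letters $A$ by exactly one, and so changes $\phi(C)$ by $(1,-1)$. One of these two choices of $z$ gives $\phi(C)=g$.
\end{proof}

\begin{cor}\label{room}
Suppose that level $j$ is null, where $k/2\leq j\leq k-1$, and that the bisection is $(j-1)$-adapted. If $|A|-(j-1)n/k$ is positive and infinite, then~\eqref{eq:goal} holds.
\end{cor}
\begin{proof}
Apply Lemma~\ref{cross} with $g=\phi(V)$. Then $(|A\setminus C|,|B\setminus C|)=r_1(j-1,k-j+1)+r_2(j+1,k-j-1)$ for integers $r_1,r_2$. They satisfy
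\[
2r_1=(j+1)n/k-|A|+O(1)\geq n/k-o(n)\quad\text{and}\quad 2r_2=|A|-(j-1)n/k+O(1)>0.
\]
So Lemma~\ref{expand} applies.
\end{proof}

\subsection{Correcting a bounded imbalance}
Corollary~\ref{room} does not cover the case where $k=2m$, level $m$ is full and $|A|-|B|$ is finite. For this we need one more device. A \emph{switcher} is an edge $f$ of type $m+1$ with distinct vertices $a,a'\in f\cap A$ such that $f-a$ and $f-a'$ are $m$-regular.

\begin{lemma}\label{switchers}
Let $k=2m$. Suppose that levels $m-1$ and $m+1$ are null, that $|A|>|B|$, and that $e_m(x)=0$ for all $x\in A$. Then switchers are abundant, or both $(m-1)$-bridges and $(m+1)$-bridges are abundant.
\end{lemma}
\begin{proof}
A union of two finite sets is finite. So it suffices to find, outside any finite set $Y$, either a switcher or bridges of both kinds. Let $S$ be a generic $(k-1)$-set of type $m$. It avoids $Y$ and has no neighbour in $Y\cap A$. By~\eqref{eq:KK},
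\[
|B\setminus S|=|B|-m+1<(n-k+2)/2\leq\delta(G).
\]
Hence $S$ has a neighbour $x\in A\setminus Y$. Let $R$ be a minimal subset of $S+x$ with $d_{m+1}(R)>0$. Since $S$ is generic, we have $x\in R$. Since $e_m(x)=0$, we have $R\neq\{x\}$.

Let $f$ be a generic edge of type $m+1$ containing $R$. By minimality, $d_{m+1}(R')=0$ for every $R'\subseteq f$ which does not contain $R$. By~\eqref{eq:adjacent}, the set $f-v$ is $m$-regular for each $v\in R\cap A$, and $(m+2)$-regular for each $v\in R\cap B$. If $|R\cap A|\geq2$, then $f$ is a switcher. So assume that $R\cap A=\{x\}$, and take $b\in R\cap B$. Then $f$ is an $(m+1)$-bridge.

Since $m\geq2$, the set $R$ fits levels $m-1$ and $m$. If $d_{m-1}(R)=0$, then $d_m(R)=1$ by~\eqref{eq:adjacent}, and so $R$ is $m$-regular. Then $f-a$ is $m$-regular for every $a\in f\cap A$, and $f$ is a switcher. Otherwise, let $f'$ be a generic edge of type $m-1$ containing $R$. The set $f'-b$ is a generic extension of $R-b$, so it is $m$-regular. The set $f'-x$ is a generic extension of $R-x\subseteq S$. As $S$ is generic and level $m-2$ is full, $f'-x$ is $(m-2)$-regular. So $f'$ is an $(m-1)$-bridge.
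\end{proof}

\begin{lemma}\label{even}
If $k=2m$ and level $m$ is full, then~\eqref{eq:goal} holds.
\end{lemma}
\begin{proof}
Make the bisection $m$-adapted, and name the sides so that $t:=|A|-|B|\geq0$. Note that $t=o(n)$ and $t\equiv n\pmod 2$. Moving a null internal set of $m$-pivots to the other side keeps the bisection $m$-adapted. By Lemma~\ref{expand}, we are done if there is a finite cycle $C$ with a port of level $m$ such that
\begin{equation}\label{eq:balance}
|C|\equiv n\pmod k\qquad\text{and}\qquad|C\cap A|-|C\cap B|=t.
\end{equation}
If $t=0$, we obtain $C$ by filling an alternating word.

Suppose that $t=1$ and that $A$ contains an $m$-pivot $x$. Choose a finite $\ell\geq20k$ with $\ell\equiv n\pmod k$, so that $\ell$ is odd. Take $P$ of size $m$ as in~\eqref{eq:shift}. We have $P\neq P-\ell$, because the sums of their elements differ by $m\ell\not\equiv0\pmod k$. So after a translation, $P\setminus(P-\ell)=\{0\}$. Put $x$ in position $0$ of a cyclic word of length $\ell$. Give each position $1,\dots,\ell-1$ the letter $A$ if and only if its residue is in $P$. By Lemma~\ref{pivot}, this word can be filled to give a cycle $C$ with a port of level $m$. Let $y=|C\cap A|-1$, and count the vertices of $A-x$ in each window. The count is $m$, except in between $1$ and $k-1$ windows through $x$, where it is $m-1$. So $m\ell-k<ky<m\ell$. This gives $y=(\ell-1)/2$, and~\eqref{eq:balance} holds.

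It follows that we are done whenever $A$ contains an internal set of $\lceil t/2\rceil$ $m$-pivots, since we can move $\lfloor t/2\rfloor$ of them to $B$. If level $m+1$ is not null, then a non-null set of vertices in $A$ are $m$-pivots. So we may assume that level $m+1$ is null. By Corollary~\ref{room} with $j=m+1$, we are then done if $t$ is infinite. If level $m-1$ is not null, we can make $t$ infinite by moving $\lfloor\sqrt n\rfloor$ $m$-pivots from $B$ to $A$. So assume that level $m-1$ is null, that $t$ is finite, and that $A$ contains fewer than $\lceil t/2\rceil$ $m$-pivots. Move all of these to $B$. For the new bisection we still have $t\geq1$, and $e_m(x)=0$ for all $x\in A$. Thus Lemma~\ref{switchers} applies.

Suppose first that both kinds of bridge are abundant. Apply Lemma~\ref{bridges} with $J=\{m-1,m+1\}$ and $g=\phi(V)$. The cycle $C$ has ports of levels $m-2$, $m$ and $m+2$. Since $t$ is finite, for one choice of sign we have
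\[
(|A\setminus C|,|B\setminus C|)=r_1(m,m)+r_2(m\pm2,m\mp2)
\]
with $r_2\geq0$ finite and $r_1=n/k+O(1)$. So Lemma~\ref{expand} applies.

Finally, suppose that switchers are abundant. For $0\leq s\leq m$, let $W_s=(AB)^s(BA)^{m-s}$. Consider the cyclic word
\[
\bigl(W_0^3\,W_1^3\cdots W_m^3\,A\bigr)^t\,(BA)^r,
\]
where $r\geq k$ is finite and chosen so that the length is congruent to $n$ modulo $k$. The word has $t$ more letters $A$ than $B$. All its windows have type $m$, except for one window at each junction $W_{s-1}W_s$. That window has type $m+1$, and it begins and ends with $A$. Fill these $mt$ windows with disjoint switchers, putting $a$ and $a'$ at the two ends. In every other window the filled part is $m$-regular. So a generic filling gives a cycle with a port of level $m$ which satisfies~\eqref{eq:balance}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We need to show~\eqref{eq:goal}. By Lemma~\ref{nonext}, we may assume that a level $j$ with $|j-k/2|\leq1$ is null. Exchanging $A$ and $B$ if necessary, we have $j\geq k/2$. Then $2\leq j\leq k-1$ and level $j-1$ is full. If $j-1<k/2$, make the bisection $(j-1)$-adapted and apply Corollary~\ref{room}. Otherwise $k=2(j-1)$, and Lemma~\ref{even} applies.
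\end{proof}

\section{Concluding remarks}

The exact codegree bound was used only twice, in Lemmas~\ref{cross} and~\ref{switchers}. Everything else needs just $\delta(G)\geq(1/2-o(1))n$. In particular, under this weaker condition we still have $\Psi(G)\geq(1/2-o(1))^n n!$ for $k\geq3$, unless some balanced partition has only $o(n^k)$ edges in a level $j$ with $|j-k/2|\leq1$.

Since the proof uses an ultraproduct, it gives no explicit value of $n_0$ and no rate for the error term. It would be interesting to know whether~\eqref{eq:KK} implies $\Psi(G)\geq n^{-O(1)}2^{-n}n!$ for each fixed $k\geq3$. Our method says nothing about the Katona--Kierstead conjecture for small $n$.

\end{document}
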